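\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Aff}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}

\begin{document}

\title{Rational \'etale neighborhoods and the Grothendieck--Serre problem
for bundles of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Grothendieck--Serre problem for the infinite-dimensional
automorphism groups of affine varieties. The main result is that
{\it over a regular scheme containing a field, every Nisnevich locally trivial
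bundle of affine planes is Zariski locally trivial}. The same holds for any
affine fibre whose automorphisms move in rational families, and it fails for
the real $2$-sphere. For the fibre $\Aff^n$ it holds after multiplying the
bundle by $\Aff^n$. We also prove that an arbitrary $\Aff^n$-fibration over a
smooth affine variety of dimension $d$ over a perfect field becomes a vector
bundle after multiplication by $\Aff^{dn}$. The proofs rest on Gabber's
presentation lemma and on a finite determinacy theorem for bundles.
\end{abstract}

\section{Main results}\label{Main}

Let $k$ be a field and $F=\Spec B$ an affine $k$-scheme of finite type. For a
$k$-algebra $R$ put $B_R=B\otimes_kR$ and $G(R)=\Aut_R(B_R)$. An $R$-algebra is
called \emph{trivial} if it is isomorphic to $B_R$. A \emph{Nisnevich
$F$-bundle} over a Noetherian $k$-scheme $S$ is an affine morphism $E\to S$ of
finite type which becomes trivial over a Nisnevich covering of $S$.
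Equivalently, it is trivial over the henselization of every local ring of $S$.

A generically trivial torsor under a reductive group over a regular scheme is
Nisnevich locally trivial (see \cite{Ni}). So the conjecture of Grothendieck
and Serre says that {\it over a regular base, Nisnevich local triviality implies
Zariski local triviality.} For rings containing a field it is proved in
\cite{FP}, \cite{Pa}. For smooth groups defined over the ground field see
\cite{CTO}, \cite{BCS}. These results apply to bundles with a projective fibre
in characteristic zero. They do not apply to $F$-bundles, because the group $G$
is in general infinite-dimensional. The basic case is $F=\Aff^n$. Here a Zariski
locally trivial bundle over an affine base is a vector bundle, by the theorem of
Bass, Connell and Wright \cite{BCW}, and the problem is whether the Zariski
topology can be replaced in that theorem by the Nisnevich one. This is clear
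for $n=1$. We solve the problem for $n=2$.

\begin{thm}\label{Plane}
Let $S$ be a regular Noetherian scheme over a field. Then every Nisnevich
$\Aff^2$-bundle over $S$ is Zariski locally trivial. If $S$ is affine, then the
bundle is $S$-isomorphic to a vector bundle.
\end{thm}

For smooth curves in characteristic zero this follows from Sathaye's theorem
\cite{Sa}. The stronger statement with the \'etale topology is asserted in
\cite[Sect.~5]{KR}. We know no proof of that assertion over a base of dimension
greater than one. Kambayashi's theorem \cite{Ka} gives triviality at the generic
point, and the passage from the generic point to a local ring is exactly the
difficulty. The \'etale question for affine spaces is raised again in
\cite{Exp}. We neither use nor claim the \'etale statement.

Only one property of the plane is needed. It is the analogue for $G$ of
Saltman's retract rationality \cite{Sal}.

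\begin{defn}\label{Rational}
Let $L\supset k$ be a field. An element $\gamma\in G(L)$ is \emph{rational} if
$\gamma=\Gamma(c)$ for some polynomial $Q\in k[u_1,\dots,u_M]$, some
$\Gamma\in G(k[u_1,\dots,u_M,1/Q])$ and some $c\in L^M$ with $Q(c)\ne0$. We say
that $F$ has \emph{property} (R) if all elements of $G(L)$ are rational for
all $L$.
\end{defn}

\begin{thm}\label{General}
Let $k$ be perfect and let $F$ have property {\rm(R)}. Then every Nisnevich
$F$-bundle over a regular Noetherian $k$-scheme is Zariski locally trivial.
\end{thm}

A product of rational elements is rational. Over any field, every automorphism
of the plane is a product of affine maps and maps $(x,y)\mapsto(x,y+p(x))$, by
the theorem of Jung and van der Kulk \cite{vdK}. Thus $\Aff^2$ has property (R)
over the prime field, and Theorem \ref{Plane} follows from Theorem
\ref{General} and \cite{BCW}. Some hypothesis on $F$ is necessary.

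\begin{thm}\label{Sphere}
Let $F$ be the surface $x^2+y^2+z^2=1$ over $\mathbb R$. There is a Nisnevich
$F$-bundle over $\Aff^1_{\mathbb R}$ which is not Zariski locally trivial.
\end{thm}

We do not know whether $\Aff^n$ has property (R) for $n\ge3$, and we do not
solve the problem in that case. We prove the following stable form, in which the
number of new variables does not depend on the base.

\begin{thm}\label{Stable}
Let $S$ be a regular Noetherian scheme over a field and let $E$ be a Nisnevich
$\Aff^n$-bundle over $S$. Then $E\times\Aff^n\to S$ is Zariski locally trivial.
\end{thm}

Theorems \ref{General} and \ref{Stable} are derived from the next result. For a
homomorphism $\psi:P\to R$ and a $P$-algebra $A$ we write
$\psi^*A=A\otimes_{P,\psi}R$.

\begin{thm}[Geometric]\label{Geometric}
Let $(P,\m)$ be the local ring of an affine space over $k$ at a point, not
necessarily closed. Let $A$ be a finitely generated $P$-algebra which is trivial
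over the henselization $P^h$ and over $\Frac P$. Then for every $N\ge1$ there is
a local $k$-endomorphism $\psi$ of $P$ such that
\begin{itemize}
\item[\rm(i)] $\psi$ induces the identity on $P/\m^N$;
\item[\rm(ii)] if $F$ has property {\rm(R)}, then $\psi^*A$ is trivial;
\item[\rm(iii)] if $F=\Aff^n$, then $(\psi^*A)[T_1,\dots,T_n]$ is a polynomial
$P$-algebra.
\end{itemize}
\end{thm}

{\it The idea of the proof of Theorem \ref{General}.}
A presentation lemma allows us to assume that the base is a local ring $P$ of an
affine space. We may also assume that the bundle is Zariski locally trivial off
the closed point. Such a bundle does not change under pull-back by an
endomorphism of $P$ close to the identity. It is trivial over some \'etale
neighborhood of the closed point. Applying the presentation lemma a second time,
we replace this neighborhood by one which is again a local ring of an affine
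space. The new neighborhood has approximate sections over $P$ itself, and an
approximate section gives the endomorphism $\psi$ of Theorem \ref{Geometric}.
Torsors over the projective line play no role.

The same tools give a result about fibrations. An \emph{$\Aff^n$-fibration} is a
flat affine morphism $E\to S$ of finite type whose fibre over every point $s$ is
isomorphic to $\Aff^n_{k(s)}$. It need not be locally trivial, even over the
complex line \cite{OAI}, \cite{ADWW}. Asanuma \cite{As} proved that over a
regular local ring $E\times\Aff^m$ is trivial for some $m$. The explicit bounds
for $m$ known to us concern the fibrations defined by residual coordinates, and
they grow exponentially with the dimension of the base \cite{EKO}, \cite{DL}.

\begin{thm}\label{Linear}
Let $S$ be a smooth variety of dimension $d$ over a perfect field and let
$E\to S$ be an $\Aff^n$-fibration. Then $E\times\Aff^{dn}\to S$ is Zariski
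locally trivial. If $S$ is affine, it is isomorphic to a vector bundle.
\end{thm}

Here is the plan of the paper. Section \ref{Pres} contains the presentation
lemma and two approximation lemmas. Finite determinacy is proved in Section
\ref{Det}, and a stable isomorphism theorem in Section \ref{Dil}. Theorem
\ref{Geometric} is proved in Section \ref{Nbhd}. We deduce Theorems
\ref{General} and \ref{Stable} in Section \ref{First} and prove Theorem
\ref{Linear} in Section \ref{Second}. Theorem \ref{Sphere} is proved in Section
\ref{Counter}.

\section{Presentations and approximation}\label{Pres}

We call a local ring \emph{geometric over $k$} if it is the local ring of a
smooth $k$-variety at some point. All ring homomorphisms are $k$-homomorphisms.

Let $P$ be a local ring of $\Spec k[t_1,\dots,t_d]$ and $\varphi:P\to R$ a local
homomorphism. Two elementary facts are used throughout. First, for any
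$a_i\in\m_R$ there is a unique local homomorphism $\psi:P\to R$ with
$\psi(t_i)=\varphi(t_i)+a_i$. Second, $\psi$ and $\varphi$ agree on all of $P$
modulo the ideal $(a_1,\dots,a_d)$.

The following statement goes back to Lindel \cite{Li} and Gabber.

\begin{prop}\label{Gabber}
Let $R$ be geometric over $k$ and $0\ne h\in\m_R$. There are a local ring $P$ of
an affine space over $k$, an essentially \'etale local homomorphism $P\to R$ and
an element $w\in\m_P$ such that $wR=\sqrt{hR}$ and $P/w^jP\to R/w^jR$ is an
isomorphism for all $j$.
\end{prop}

\begin{proof}
Write $R=\mathcal O_{X,x}$, where $h$ is regular on the smooth affine variety
$X$, and let $Z$ be the reduced zero locus of $h$. Gabber's lemma gives an open
$U\subset X$ containing $x$ and an \'etale morphism $\pi$ from $U$ to an open
subscheme of an affine space, such that $\pi|_{Z\cap U}$ is a closed immersion
and $\pi^{-1}(\pi(Z\cap U))=Z\cap U$. See \cite[Thm.~3.1.1]{CHK} for infinite
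$k$. For finite $k$ apply \cite{HK} at a closed specialization of $x$. Let $P$
be the local ring at $\pi(x)$ and $w$ an equation of the reduced divisor
$\pi(Z\cap U)$. Then $wR=\sqrt{hR}$ and $P/wP=R/wR$. The assertion for all $j$
follows by induction, since $w$ is a nonzerodivisor in both rings.
\end{proof}

\begin{rem}\label{Patch}
Let $A$ be a finitely generated $R$-algebra which is trivial over $R_h=R_w$.
Glue $A$ to the trivial $P_w$-algebra \cite[Tag~05ES]{SP}. We get a $P$-algebra
$A_0$, trivial over $P_w$, with $A_0\otimes_PR\cong A$. It is finitely
generated, since $R$ is faithfully flat over $P$. The primes of $P$ containing
$w$ correspond bijectively to the primes of $R$ containing $w$, with the same
residue fields and the same henselizations. Hence, if $A$ defines a Nisnevich
$F$-bundle or an $\Aff^n$-fibration, then so does $A_0$.
\end{rem}

\begin{lem}\label{Lattice}
Let $P$ be a local ring of $\Spec k[t_1,\dots,t_d]$ and $0\ne f\in P$. Let $A$
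be a flat finitely generated $P$-algebra with a given identification
$A_f=B_{P_f}$. There is an integer $\nu\ge1$ with the following property. Let
$R$ be a local domain and $\varphi,\psi:P\to R$ local homomorphisms with
$\varphi(f)\ne0$ and
$$\psi(t_i)-\varphi(t_i)\in\varphi(f)^\nu\,\m_R\quad\text{for all } i.$$
Then $\psi(f)/\varphi(f)$ is a unit of $R$, and $\varphi^*A=\psi^*A$ as
subalgebras of $B_{R[1/\varphi(f)]}$.
\end{lem}

\begin{proof}
The maps $\varphi$ and $\psi$ agree modulo $\varphi(f)^\nu\m_R$. So
$\psi(f)=\varepsilon\varphi(f)$ for a unit $\varepsilon$, and the hypothesis is
symmetric in $\varphi$ and $\psi$. By flatness $A\subset B_{P_f}$, and both
$\varphi^*A$ and $\psi^*A$ embed in $B_{R[1/\varphi(f)]}$.

Let $a_1,\dots,a_r$ generate $A$. Choose a finite-dimensional subspace
$B_0\subset B$ and $e\ge1$ such that $f^ea_j\in B_0\otimes P$ for all $j$ and
$f^eB_0\subset A$. Put $\nu=2e$. Applying $\varphi$ and $\psi$ to coefficients,
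we get
$$\varepsilon^e\psi(a_j)-\varphi(a_j)
=\varphi(f)^{-e}\bigl(\psi(f^ea_j)-\varphi(f^ea_j)\bigr)
\in\varphi(f)^e(B_0\otimes R)\subset\varphi^*A.$$
Thus $\psi^*A\subset\varphi^*A$. The other inclusion holds by symmetry.
\end{proof}

\begin{lem}\label{Approx}
Let $R\supset k$ be a local domain and $0\ne w\in\m_R$. Let $Q$ and $\Gamma$ be
as in Definition \ref{Rational}, and let $c\in(R_w)^M$ satisfy
$Q(c)\in R_w^\times$. If $j$ is large enough, then every $c_0\in c+w^jR^M$
satisfies $Q(c_0)\in R_w^\times$ and
$$\Gamma(c_0)(B_R)=\Gamma(c)(B_R)\quad\text{inside } B_{R_w}.$$
\end{lem}

\begin{proof}
For large $j$ we have $Q(c_0)/Q(c)\in1+wR\subset R^\times$. It follows that for
each $g\in k[u_1,\dots,u_M,1/Q]$ there is an $e$, independent of $j$ and $c_0$,
with $g(c_0)-g(c)\in w^{j-e}R$. Therefore for each fixed $b\in B_{R_w}$ there is
such an $e$ with
\begin{equation}\label{close}
\Gamma(c_0)^{\pm1}(b)-\Gamma(c)^{\pm1}(b)\in w^{j-e}(B_1\otimes R),
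\end{equation}
where $B_1\subset B$ is a finite-dimensional subspace depending only on $\Gamma$
and $b$.

Let $b_1,\dots,b_r$ generate $B$ and put $\theta=\Gamma(c)^{-1}\Gamma(c_0)$.
Take (\ref{close}) with the plus sign and $b=b_i$, and apply the fixed map
$\Gamma(c)^{-1}$. This gives $\theta(b_i)-b_i\in B_R$ for large $j$. Take
(\ref{close}) with the minus sign and $b=\Gamma(c)(b_i)$. This gives
$\theta^{-1}(b_i)-b_i\in B_R$ for large $j$. Hence $\theta(B_R)=B_R$.
\end{proof}

\section{Finite determinacy}\label{Det}

In this section $F$ is arbitrary. The use of an ideal in the next proof is
modelled on Quillen's proof of his patching theorem \cite{Qu}.

\begin{thm}\label{Determinacy}
Let $(P,\m)$ be a local ring of $\Spec k[t_1,\dots,t_d]$. Let $A$ be a flat
finitely generated $P$-algebra which is trivial over $P_\p$ for every prime
$\p\ne\m$. Then there is an $N$ such that $\psi^*A\cong A$ for every local
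endomorphism $\psi$ of $P$ inducing the identity on $P/\m^N$.
\end{thm}

\begin{proof}
Call an ideal $\mathfrak a\subset P$ \emph{good} if $\varphi^*A\cong\psi^*A$
whenever $R$ is a Noetherian local domain and $\varphi,\psi:P\to R$ are local
homomorphisms with $\psi(t_i)-\varphi(t_i)\in\varphi(\mathfrak a)\m_R$ for all
$i$.

{\it The sum of two good ideals $\mathfrak a$, $\mathfrak b$ is good.}
Put $J=\varphi(\mathfrak a+\mathfrak b)R$ and suppose that
$\psi(t_i)-\varphi(t_i)\in J\m_R$. Then $\varphi$ and $\psi$ agree modulo
$J\m_R$. So the ideal $\varphi(\mathfrak a)R+\psi(\mathfrak b)R$ lies in $J$ and
generates $J$ modulo $J\m_R$. By Nakayama's lemma it equals $J$. Thus we can
write
$$\psi(t_i)-\varphi(t_i)=\alpha_i-\beta_i,\qquad
\alpha_i\in\varphi(\mathfrak a)\m_R,\quad\beta_i\in\psi(\mathfrak b)\m_R.$$
Define $\chi:P\to R$ by $\chi(t_i)=\varphi(t_i)+\alpha_i=\psi(t_i)+\beta_i$.
Then $\varphi^*A\cong\chi^*A$ because $\mathfrak a$ is good, and
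$\psi^*A\cong\chi^*A$ because $\mathfrak b$ is good.

Since $P$ is Noetherian, there is a largest good ideal $\mathfrak a$. Let
$\p\ne\m$ be a prime. As $A$ is finitely presented, it is trivial over $P_f$ for
some $f\notin\p$. By Lemma \ref{Lattice} the ideal $f^\nu P$ is good; note that
if $\varphi(f)=0$, then the condition forces $\psi=\varphi$. So
$\mathfrak a\not\subset\p$. Therefore $\mathfrak a\supset\m^{N-1}$ for some $N$.
It remains to take $R=P$ and $\varphi=\mathrm{id}$.
\end{proof}

\section{Dilatations and stable isomorphisms}\label{Dil}

This section is not needed for Theorems \ref{Plane} and \ref{General}. Its
result is a variant of Asanuma's stable isomorphisms \cite{As}. The proof uses
Danielewski's device \cite{Da} of a scheme fibred in two ways.

\begin{prop}\label{Swap}
Let $R$ be geometric over $k$ and $0\ne f\in R$. Let $X$ and $Y$ be
$\Aff^n$-fibrations over $R$ which are isomorphic over $R/fR$. Suppose that
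$X\times\Aff^m$ and $Y\times\Aff^m$ are Zariski locally trivial over $R_f$. Then
$X\times\Aff^{m+n}\cong Y\times\Aff^{m+n}$ over $R$.
\end{prop}

\begin{lem}\label{Thin}
Let $R$ be a Noetherian domain and $0\ne f\in R$. Let $O$ be a smooth
$R$-algebra of relative dimension $r$ with $O_f=\Sym(V)$ for a projective
$R_f$-module $V$. For all large $N$ the following holds. Let $C\supset R$ be a
Noetherian domain and $I$ the kernel of a $C$-homomorphism
$O\otimes_RC\to C/f^NC$. Then the dilatation
$$D=(O\otimes_RC)[I/f^N]\subset(O\otimes_RC)_f$$
is, Zariski locally on $\Spec C$, a polynomial algebra in $r$ variables.
\end{lem}

\begin{proof}
{\it The morphism $\Spec D\to\Spec C$ is smooth and surjective.}
This is clear over $C_f$. A point of $\Spec D$ at which $f$ vanishes lies over
the closed subscheme defined by $I$. Near a point of that subscheme we have
$I=(f^N,x_1,\dots,x_r)$, where $x_1,\dots,x_r$ are \'etale coordinates over $C$.
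Dilatations commute with flat base change. So there $D$ is obtained by an
\'etale base change from $C[x_1,\dots,x_r]\subset C[x_1/f^N,\dots,x_r/f^N]$.
The claim follows.

Call the elements of $C_f\oplus(V\otimes_{R_f}C_f)$ \emph{linear}.
{\it The $C$-algebra $D$ is generated by linear elements.}
Let $y_1,\dots,y_s$ generate the algebra $O$, and let $z_1,\dots,z_l\in O\cap V$
generate the $R_f$-module $V$. Choose $e$ such that $f^ey_j=p_j(z)$ for some
polynomials $p_j$ over $R$. Let $N\ge e$. Choose $a_j,b_i\in C$ with
$y_j-a_j\in I$ and $z_i-b_i\in I$, and put
$$\eta_j=(y_j-a_j)/f^N,\qquad\zeta_i=(z_i-b_i)/f^N.$$
The $\eta_j$ generate $D$, and the $\zeta_i$ are linear elements of $D$.
Taylor's formula gives
$$f^e(a_j+f^N\eta_j)=p_j(b)+f^N\sum_i\partial_ip_j(b)\,\zeta_i+f^{2N}r_j(\zeta)$$
with polynomials $r_j$ over $C$. So the elements
$\eta_j-f^{N-e}r_j(\zeta)\in D$ are linear. Together with the $\zeta_i$ they
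generate $D$.

Now let $\p$ be a prime of $C$ and $\mathfrak q$ a prime of $D$ above it. By
faithful flatness $D_{\mathfrak q}\cap\Frac C=C_\p$. Among the linear generators
choose $\ell_1,\dots,\ell_r$ whose differentials form a basis of
$\Omega_{D/C}$ at $\mathfrak q$. Then $1,\ell_1,\dots,\ell_r$ form a basis of
the linear functions over $\Frac C$. So any linear generator has the form
$\ell=c_0+\sum c_i\ell_i$ with $c_i\in\Frac C$. The equality
$d\ell=\sum c_i\,d\ell_i$ shows that $c_1,\dots,c_r\in D_{\mathfrak q}$, and
then $c_0\in D_{\mathfrak q}$ as well. Hence all $c_i$ lie in $C_\p$, and
$D\otimes_CC_\p=C_\p[\ell_1,\dots,\ell_r]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Swap}]
By \cite{BCW}, $X\times\Aff^m$ and $Y\times\Aff^m$ are vector bundles over
$R_f$. Take $N$ so large that Lemma \ref{Thin} applies to the coordinate rings
of both. Since $X$ and $Y$ are smooth and affine over $R$, the given isomorphism
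lifts to an isomorphism $\alpha$ over $R/f^NR$. Let $J$ be the ideal of the graph
of $\alpha$ in $\mathcal O(X\times_RY)$, and put
$$W=\Spec\mathcal O(X\times_RY)[J/f^N].$$
After rescaling the coordinates of $\Aff^m$ by $f^N$, the scheme $W\times\Aff^m$
becomes the dilatation of $X\times_R(Y\times\Aff^m)$ along the section
$(\alpha,0)$ defined modulo $f^N$. By Lemma \ref{Thin} with $C=\mathcal O(X)$,
and by \cite{BCW}, it is a vector bundle of rank $m+n$ over $X$. By symmetry it
is also a vector bundle of rank $m+n$ over $Y$.

By \cite[Cor.~3.5]{As} the algebras $\mathcal O(X)$ and $\mathcal O(Y)$ are
stably polynomial over $R$. So they are retracts of polynomial $R$-algebras,
over which finitely generated projective modules are free \cite{Li}. Hence both
vector bundles are trivial, and
$X\times\Aff^{m+n}\cong W\times\Aff^m\cong Y\times\Aff^{m+n}$.
\end{proof}

\section{Rational \'etale neighborhoods}\label{Nbhd}

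\begin{proof}[Proof of Theorem \ref{Geometric}]
We may assume that $\m\ne0$. Let $t_1,\dots,t_d$ be the coordinates of the
affine space. The algebra $A$ is flat, since it is trivial over $P^h$. Fix
$0\ne f\in\m$ and an identification $A_f=B_{P_f}$. There is an essentially
\'etale local homomorphism $q:P\to R$, with trivial residue field extension,
such that $q^*A$ is trivial. Thus
$$q^*A=\gamma(B_R)\quad\text{for some }\gamma\in G(R[1/q(f)]).$$
The ring $R$ is geometric over $k$. If $F$ has property (R), write
$\gamma=\Gamma(c)$ over $\Frac R$ as in Definition \ref{Rational}, and choose a
nonzero multiple $h$ of $q(f)$ with $c\in(R_h)^M$ and $Q(c)\in R_h^\times$.
Otherwise put $h=q(f)$.

Apply Proposition \ref{Gabber} to $R$ and $h$. We get a local ring $(P',\m')$ of
an affine space, a homomorphism $\iota:P'\to R$ and an element $w\in\m'$. Let
$j\ge N$ be large. Since $P'/w^jP'=R/w^jR$, we can lift the elements $q(t_i)$
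modulo $w^j$ to $P'$. This defines a local homomorphism
$$q_0:P\to P'\quad\text{with}\quad\iota q_0\equiv q\pmod{w^jR}.$$
The element $q(f)$ divides a power of $w$. So for large $j$ Lemma \ref{Lattice}
applies to $q$ and $\iota q_0$. It shows that $\iota q_0(f)$ is a unit in $R_w$.
By faithful flatness $q_0(f)$ is a unit in $P'_w$. Hence $q_0^*A$ is a
subalgebra of $B_{P'_w}$ and is trivial over $P'_w$. The same lemma gives
\begin{equation}\label{same}
(q_0^*A)\otimes_{P'}R=q^*A=\gamma(B_R)\quad\text{inside } B_{R_w}.
\end{equation}

Both $q$ and $\iota$ induce isomorphisms modulo the $N$-th powers of the maximal
ideals, and $w^j\in\m_R^N$. So $q_0$ induces an isomorphism
$P/\m^N\to P'/\m'^N$. {\it Its inverse lifts to a local homomorphism
$\rho:P'\to P$.} Indeed, $P'$ is a localization of a polynomial ring, so it is
enough to lift the images of the variables. Put $\psi=\rho q_0$. Then (i) holds,
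and $\psi^*A=\rho^*(q_0^*A)$. It remains to prove (ii) and (iii) with $q_0^*A$
in place of $\psi^*A$.

(ii) Since $R_w=P'_w+w^jR$, there is $c_0\in(P'_w)^M$ with $c_0\in c+w^jR^M$.
For large $j$ Lemma \ref{Approx} shows that $Q(c_0)$ is a unit in $R_w$, hence
in $P'_w$. So $\gamma_0=\Gamma(c_0)$ lies in $G(P'_w)$, and by the same lemma
$\gamma_0(B_R)=\gamma(B_R)$. By (\ref{same}) the two $P'$-submodules $q_0^*A$
and $\gamma_0(B_{P'})$ of $B_{P'_w}$ become equal after the faithfully flat base
change $\iota$. So they are equal, and $q_0^*A$ is trivial.

(iii) By (\ref{same}) the algebra $q_0^*A$ is trivial over $R/wR=P'/wP'$. It is
also flat, and trivial over $P'_w$. Apply Proposition \ref{Swap} to the ring
$P'$ and the element $w$, with $X=\Spec q_0^*A$, $Y=\Aff^n_{P'}$ and $m=0$.
\end{proof}

\section{First application: Zariski local triviality}\label{First}

\begin{proof}[Proof of Theorems \ref{General} and \ref{Stable}]
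In Theorem \ref{Stable} let $k$ be the prime field and $F=\Aff^n$. So $k$ is
perfect in both theorems. We may assume that $S=\Spec R$ is local and write
$E=\Spec A$. Put $\widetilde A=A$ in the first theorem and
$\widetilde A=A[T_1,\dots,T_n]$ in the second. We have to show that
$\widetilde A$ is trivial, with the fibre $F$ or $\Aff^{2n}$ respectively.

By Popescu's theorem \cite[Tag~07GC]{SP}, $R$ is a filtered colimit of smooth
$k$-algebras. Choose a Nisnevich covering trivializing $A$. It has sections over
the strata of a finite stratification of $\Spec R$ \cite[Lemma~3.1.5]{MV}. The
algebra, the covering, the stratification, the sections and the trivialization
descend to one of the smooth algebras. So we may assume that $R$ is geometric
over $k$ and is not a field.

The algebra $A$ is trivial over $\Frac R$, hence over $R_h$ for some
$0\ne h\in\m_R$. By Proposition \ref{Gabber} and Remark \ref{Patch} we may
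assume that $R=P$ is a local ring of an affine space.

Suppose that $\widetilde A$ is not trivial. Localize $P$ at a prime which is
minimal among the primes $\p$ such that $\widetilde A_\p$ is not trivial. Then
$\widetilde A$ satisfies the hypotheses of Theorem \ref{Determinacy}. Let $N$ be
given by that theorem. Let $\psi$ be given by Theorem \ref{Geometric} for $A$
and $N$. Then $\widetilde A\cong\psi^*\widetilde A$, and $\psi^*\widetilde A$ is
trivial. This contradiction proves both theorems.
\end{proof}

\begin{cor}
Let $\Spec R$ be a smooth affine variety over a field and $A$ a finitely
generated $R$-algebra. Suppose that for every prime $\p$ the algebra
$A\otimes_R\widehat{R_\p}$ is a polynomial ring in two variables over the
completion $\widehat{R_\p}$. Then $A$ is the symmetric algebra of a projective
$R$-module of rank two.
\end{cor}

\begin{proof}
The functor of isomorphisms between two finitely presented algebras commutes
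with filtered colimits. By Artin's approximation theorem \cite[Thm.~1.12]{Ar},
$A$ is therefore polynomial over each henselization $R_\p^h$. Apply Theorem
\ref{Plane}.
\end{proof}

\section{Second application: a linear bound in Asanuma's theorem}\label{Second}

\begin{lem}\label{Coord}
Let $k'$ be a field, $d\ge2$, and let $y$ be a closed point of $\Aff^d_{k'}$
whose residue field $\kappa$ is separable over $k'$. After a polynomial change
of coordinates, $t_d$ vanishes at $y$.
\end{lem}

\begin{proof}
Let $\alpha_i=t_i(y)$ and $\kappa'=k'(\alpha_2,\dots,\alpha_d)$. It suffices to
find $\beta\in\kappa'$ with $k'(\alpha_1+\beta)=\kappa$. Indeed, after adding to
$t_1$ a polynomial in $t_2,\dots,t_d$ we then have $\kappa=k'(\alpha_1)$, and we
subtract from $t_d$ a suitable polynomial in $t_1$.

There are finitely many maximal proper subfields $\kappa_0\subset\kappa$
containing $k'$. The set of $\beta\in\kappa'$ with $\alpha_1+\beta\in\kappa_0$
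is empty if $\kappa_0\supset\kappa'$. Otherwise it is empty or a coset of the
proper subfield $\kappa_0\cap\kappa'$ of $\kappa'$. If $k'$ is infinite, these
cosets do not cover $\kappa'$. If $k'$ is finite, these proper subfields of
$\kappa'$ have distinct prime indices, so the sum of their cardinalities is less
than that of $\kappa'$. In both cases $\beta$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Linear}]
Let $k$ be the perfect ground field. By \cite{BCW} it is enough to prove the
following by induction on $d$: if $R$ is geometric over $k$ of dimension at most
$d$ and $X$ is an $\Aff^n$-fibration over $R$, then $X\times\Aff^{dn}$ is
trivial. For $d=0$ this is the definition of a fibration. For $d=1$ apply
Proposition \ref{Swap} with a uniformizer $f$, with $Y=\Aff^n_R$ and $m=0$.

Let $\dim R=d\ge2$. Lift to $R$ a separating transcendence basis of its residue
field over $k$. The lifts generate a field $k'\subset R$, and $R$ is the local
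ring of a smooth $k'$-variety at a closed point with separable residue field.
The fibration $X$ is generically trivial. By Proposition \ref{Gabber} over $k'$
and Remark \ref{Patch} we may assume that $R$ is the local ring of $\Aff^d_{k'}$
at such a point. By Lemma \ref{Coord} we may assume that $t_d\in\m_R$.

Then $R$ contains a local ring $R_0$ of $\Spec k'[t_1,\dots,t_{d-1}]$ which maps
isomorphically onto $R/t_dR$. Both $R$ and $R_0$ are geometric over $k$. Regard
the restriction of $X$ to $R/t_dR$ as a fibration over $R_0$, and let $Y$ be its
base change to $R$. Then $X$ and $Y$ are isomorphic modulo $t_d$.

Put $m=(d-1)n$. Since $\dim R_0=d-1$, the fibration $Y\times\Aff^m$ is trivial
by induction. The local rings of $R[1/t_d]$ have dimension less than $d$, so
$X\times\Aff^m$ is Zariski locally trivial over $R[1/t_d]$. Proposition
\ref{Swap} gives $X\times\Aff^{dn}\cong Y\times\Aff^{dn}$, and the latter is
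trivial.
\end{proof}

\section{A bundle of spheres}\label{Counter}

Let $B=\mathbb R[x,y,z]/(x^2+y^2+z^2-1)$. Like the projective modules of
Ojanguren and Sridharan \cite{OS}, our example comes from an anisotropic form
which becomes isotropic at a point of the base. The following lemma is classical
(compare \cite{GD}).

\begin{lem}\label{Rigid}
Let $K=\mathbb R(s)$. Every $g\in G(K)$ preserves the $K$-span of $1,x,y,z$.
\end{lem}

\begin{proof}
Let $\overline F$ be the projective closure of $F_K$ and $\Delta$ its smooth
conic at infinity. Then $\Delta(K)=\emptyset$. Regard $g$ as a birational map of
$\overline F$, and take its minimal resolution $p,q:Z\to\overline F$ over an
algebraic closure of $K$. We have $p^{-1}(\Delta)=q^{-1}(\Delta)$, since $g$ is
an automorphism of $F$.

A $(-1)$-curve contracted by $p$ lies over $\Delta$. By minimality it is not
contracted by $q$. So it is the strict transform of $\Delta$ under $q$, and
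there is at most one such curve. Over each point of indeterminacy of $g$ there
is at least one. Hence $g$ has at most one geometric point of indeterminacy.
Such a point would lie in $\Delta(K)$, so there is none. The same applies to
$g^{-1}$. Thus $g$ is an automorphism of the pair $(\overline F,\Delta)$ and
preserves $H^0(\overline F,\mathcal O(\Delta))$, which is the span of
$1,x,y,z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sphere}]
Put $\pi=s^2+1$. The homomorphism $\mathbb R[s]\to\mathbb C[s,1/(s+i)]$ is
\'etale and is an isomorphism modulo $\pi$. Together with $\mathbb R[s,1/\pi]$
it forms an elementary Nisnevich covering of the line.

With $u=x+iy$ and $v=x-iy$ the equation of $F$ becomes $uv=1-z^2$. Define
$\gamma\in G(\mathbb C[s,1/\pi])$ by
$$\gamma(u)=u,\qquad\gamma(z)=z'=z+\frac{u^2}{\pi},\qquad
\gamma(v)=v'=v-\frac{2uz}{\pi}-\frac{u^3}{\pi^2}.$$
Glue the trivial bundles over the two members of the covering by $\gamma$. We
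get a Nisnevich $F$-bundle $\Spec A$ over $\Aff^1_{\mathbb R}$.

Let $R=\mathbb R[s]_{(\pi)}$ and $R'=\mathbb C[s]_{(s-i)}$. Then
$\Lambda=A\otimes_{\mathbb R[s]}R'$ equals $\gamma(B_{R'})$. It is a free
$R'$-module whose basis consists of the monomials $u^az'^b$ with $a,b\ge0$ and
$v'^az'^b$ with $a\ge1$, $b\ge0$.

Suppose that $A$ is trivial over $R$. Then $A\otimes_{\mathbb R[s]}R=g(B_R)$ for
some $g\in G(\mathbb R(s))$. By Lemma \ref{Rigid} the $R'$-algebra $\Lambda$ is
generated by elements of the form
$$\varepsilon+\alpha u+\beta z+\delta v
=\varepsilon+\alpha u+\beta z'-\frac{\beta}{\pi}u^2
+\delta v'+\frac{2\delta}{\pi}uz'-\frac{\delta}{\pi^2}u^3$$
with coefficients in $\mathbb C(s)$. Such an element lies in $\Lambda$ only if
$\beta\in\pi R'$ and $\delta\in\pi^2R'$. Its image in
$\Lambda/\pi\Lambda\cong B_{\mathbb C}$ then lies in $\mathbb C[u]$. So these
elements do not generate $\Lambda$. Hence the bundle is not trivial over any
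Zariski neighborhood of the point $\pi=0$.
\end{proof}

\end{document}
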